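\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newenvironment{dwd}[1][Proof.]{\par\noindent{\bf #1}}{\par\rightline{$\blacksquare$}}
\newtheorem{theo}{Theorem}
\newtheorem{lema}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{rema}{Remark}

\def\ccA{{\cal A}}
\def\ccC{{\cal C}}
\def\ccT{{\cal T}}
\def\va{\varepsilon}
\def\ra{\rightarrow}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\R{{\mathbb R}}
\def\ls{\leqslant}
\def\gs{\geqslant}

\begin{document}
\title{\bf On the optimality of chaining under increment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(T,d)$ be a metric space and let $S(T,d,\varphi)$ be the largest mean oscillation of a process with
$$
\|X(s)-X(t)\|_{\varphi}\ls d(s,t),\quad s,t\in T.
$$
We prove that each such process can be bounded by $KS(T,d,\varphi)$ using only chaining along one tree and the union bound. This holds on every metric space, including those on which majorizing measures fail, under a mild regularity assumption on the Orlicz function $\varphi$. For $\varphi(x)=x^p$, $1<p<\infty$, the constant $K$ is universal. The proof gives a necessary and sufficient condition for sample boundedness in terms of minimal spanning trees of random samples, and for moment conditions on compact groups an entropy formula. The theorem extends to domination in convex order and to norms depending on the pair $s,t$. We also show that for unrestricted increment conditions chaining is not optimal.
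\end{abstract}

\section{Introduction}

Let $X(t)$, $t\in T$ be a real process with integrable increments. For a pair $e=\{s,t\}$ we write $|X(e)|:=|X(s)-X(t)|$. A \emph{chain} on a finite set $F\subset T$ is a spanning tree of $F$ whose edges carry thresholds $a_e\gs 0$. If $[s,t]$ denotes the path from $s$ to $t$ in the tree, then
$$
|X(s)-X(t)|\ls \sum_{e\in[s,t]}a_e+\sum_{e}(|X(e)|-a_e)_+ ,
$$
where the last sum runs over all edges of the tree. We define
$$
\Gamma(X,F):=\inf\Big\{\max_{s,t\in F}\sum_{e\in[s,t]}a_e+\sum_e\E(|X(e)|-a_e)_+\Big\},
$$
with the infimum over all chains on $F$, and $\Gamma(X):=\sup_F\Gamma(X,F)$. Expected suprema over $T$ are also understood as suprema over finite subsets. Thus
\begin{equation}\label{chain}
\E\sup_{s,t\in T}|X(s)-X(t)|\ls \Gamma(X).
\end{equation}
This is the chaining argument of Kolmogorov with all its parameters optimized.
\smallskip

\noindent
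By an Orlicz function we mean a convex, strictly increasing $\varphi:\R_+\ra\R_+$ with $\varphi(0)=0$ and $\varphi(x)/x\ra\infty$ as $x\ra\infty$. We put $\|f\|_\varphi:=\inf\{c>0:\E\varphi(|f|/c)\ls1\}$. Given a metric $d$ on $T$, let $S(T,d,\varphi)$ be the supremum of the left-hand side of (\ref{chain}) over all processes with
\begin{equation}\label{incr}
\|X(s)-X(t)\|_\varphi\ls d(s,t),\quad s,t\in T.
\end{equation}
For compact $T$ this number is finite exactly when all separable processes satisfying (\ref{incr}) are a.s. bounded (M. Talagrand \cite{Tal}, Theorem 2.3).
\smallskip

\noindent
Denote by $V(\varphi)$ the total variation of $\varphi(x)/(x\varphi'(x))$ on $[\varphi^{-1}(1),\infty)$, where $\varphi'$ is the right derivative. It equals $0$ for $x^p$, and it is at most $1$ for $e^{x^\beta}-1$, $\beta\gs1$ and for $x\log^\beta(1+x)$, $\beta>0$. It is finite whenever $x\varphi'(x)/\varphi(x)$ is eventually monotone. The letter $C$ stands for universal constants.

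\begin{theo}\label{t1}
Suppose $V(\varphi)<\infty$. For each metric space $(T,d)$ and each process $X$ which satisfies (\ref{incr}),
$$
\Gamma(X)\ls C(1+V(\varphi))\,S(T,d,\varphi).
$$
\end{theo}
To place the result, recall that a probability measure $m$ on $T$ is called majorizing if
$$
\sup_{t\in T}\int_0^{\mathrm{diam}\,T}\varphi^{-1}\Big(\frac1{m(B(t,\va))}\Big)d\va<\infty .
$$
The notion goes back to X. Fernique \cite{Fer}. Completing results of \cite{Tal}, W. Bednorz \cite{Bed1} proved that a majorizing measure always gives $S(T,d,\varphi)<\infty$. Converse results are known for $\varphi$ of exponential growth (see \cite{Tal}) and when $d^q$ is a metric for some $q>1$ (see \cite{Bed3}). In general the converse fails. Talagrand found the exact condition for Euclidean balls and for concave metrics on an interval. Bednorz \cite{Bed2} extended this to balls of normed spaces with metrics $\eta(\|s-t\|)$, $\eta$ concave, and stated the case of a general metric space as an open problem. His proof is based on a Sobolev inequality, which averages over a continuum of paths. Theorem \ref{t1} shows that, for regular $\varphi$, a single tree does equally well, provided the chain may depend on the law of the process and not only on $d$.
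\smallskip

\noindent
The proof identifies $S(T,d,\varphi)$ in geometric terms, and it works for a wider class of conditions. If $f$ is a random variable or a function on $(0,1]$, let $f^*$ be the nonincreasing rearrangement of $|f|$ and $f^{**}(u):=\frac1u\int_0^uf^*$. We write $f\prec g$ if $f^{**}\ls g^{**}$. Equivalently, $\E\Phi(|f|)\ls\E\Phi(|g|)$ for all convex nondecreasing $\Phi$. A norm on functions on $(0,1]$, with the value $\infty$ allowed, is \emph{symmetric} if $f\prec g$ implies $\|f\|\ls\|g\|$ and $0\ls f_n\uparrow f$ implies $\|f_n\|\uparrow\|f\|$. For a random variable we set $\|f\|:=\|f^*\|$.
\smallskip

\noindent
An \emph{increment condition} $\ccC$ on a set $T$ is a system of inequalities
$$
\|X(s)-X(t)\|_{s,t}\ls1,\quad s\neq t,
$$
where each $\|\cdot\|_{s,t}$ is a symmetric norm. Let $S(\ccC)$ and $\Gamma(\ccC)$ be the suprema of the two sides of (\ref{chain}) over all processes which satisfy $\ccC$.
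\smallskip

\noindent
For a pseudometric $\rho$ and a finite set $A$ let $L_\rho(A)$ be the length of a minimal spanning tree of $A$. Let $\mu$ be a finitely supported probability measure on $T$ and $\omega_0,\omega_1,\ldots$ independent points with the law $\mu$. We consider the mean length of an edge and the mean distance to the nearest neighbour,
$$
m_n(\rho,\mu):=\frac1n\,\E L_\rho(\{\omega_0,\ldots,\omega_n\}),\qquad
q_n(\rho,\mu):=\E\min_{1\ls i\ls n}\rho(\omega_0,\omega_i).
$$
A sequence $(\rho_n)_{n\gs1}$ of pseudometrics on $T$ is \emph{admissible} if
$$
\Big\|\sum_{n\gs1}\rho_n(s,t)1_{(0,1/n]}\Big\|_{s,t}\ls1,\quad s\neq t.
$$
Taking the supremum over all admissible sequences and all $\mu$, we define
$$
\tau(\ccC):=\sup\sum_{n\gs1}m_n(\rho_n,\mu).
$$
Finally, for $c>0$ let $D_cf(u):=f(u/c)$, where $f$ is extended by $0$ beyond $1$. Our main result is the following.

\begin{theo}\label{t2}
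For each increment condition, $\frac12\tau(\ccC)\ls S(\ccC)\ls\Gamma(\ccC)$. The reverse inequality
\begin{equation}\label{main}
\Gamma(\ccC)\ls K\tau(\ccC)
\end{equation}
holds in each of the following cases.
\begin{enumerate}
\item[(A)] $\ccC$ is the condition (\ref{incr}) and $V(\varphi)<\infty$. Here $K=C(1+V(\varphi))$.
\item[(B)] For some $M\gs1$ and $0<\va\ls\frac12$ all the norms satisfy
$$
\|D_cf\|_{s,t}\ls M\max(c^{\va},c^{1-\va})\|f\|_{s,t},\quad c>0 .
$$
Here $K$ depends only on $M$ and $\va$.
\item[(C)] $\ccC$ is the condition $X(s)-X(t)\prec d(s,t)\xi$, where $\xi\gs0$ is any integrable, unbounded random variable. Here $K$ is universal.
\end{enumerate}
\end{theo}
Case (A) contains Theorem \ref{t1}. Case (B) covers each symmetric norm with nontrivial Boyd indices, in particular (\ref{incr}) when $\varphi$ and its conjugate satisfy the $\Delta_2$ condition (see \cite{LT}, Section 2.b). It also allows several moment conditions at once, with different metrics and with exponents depending on $s,t$, as long as the exponents stay in a compact subset of $(1,\infty)$.
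\smallskip

\noindent
We list the forms which the criterion takes in the basic situations. The sign $\asymp$ means equality up to universal factors, and $\asymp_p$ up to factors depending on $p$.

\begin{coro}\label{c1}
In the case (C), with $n(a):=\lceil1/\P(\xi>a)\rceil$,
$$
S(\ccC)\asymp\sup_\mu\int_0^\infty m_{n(a)}(d,\mu)\,da .
$$
\end{coro}

\begin{coro}\label{c2}
For each metric space and $1<p<\infty$,
$$
S(T,d,x^p)\asymp_p\sup\sum_{k\gs0}2^{k/p}q_{2^k}(d_k,\mu),
$$
where the supremum is over all $\mu$ and all pseudometrics $d_k$ with $\sum_kd_k^p\ls d^p$.
\end{coro}
Let $e_k(\rho)$ be the infimum of those $\va$ for which $2^k$ closed $\rho$-balls of radius $\va$ cover $T$.

\begin{coro}\label{c3}
Suppose a compact group of isometries acts transitively on $(T,d)$. Then for $1<p<\infty$,
$$
S(T,d,x^p)\asymp_p\sup\sum_{k\gs0}2^{k/p}e_k(d_k),
$$
where the supremum is over invariant pseudometrics $d_k$ with $\sum_kd_k^p\ls d^p$.
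\end{coro}
The classical entropy bound is the same sum with all $d_k=d$. So it loses because it lets every level use the whole metric, while in fact the levels have to share it. Here is an example in which the supremum can be evaluated. Intermediate exponents of this kind are known for anisotropic Lipschitz classes on a cube, see \cite{Kol}.

\begin{coro}\label{c4}
Let $\beta>0$, $\va_j:=2^{-j}(j+1)^{-\beta}$, $\va_\infty:=0$. On $T=(\R/\mathbb{Z})\times\{0,1\}^{\mathbb N}$ put $d((x,z),(x',z')):=|x-x'|+\va_{z\wedge z'}$, where $z\wedge z'$ is the length of the common initial segment. Then $S(T,d,x^2)<\infty$ if and only if $\beta>3/2$, whereas a majorizing measure exists if and only if $\beta>2$.
\end{coro}
One could expect that chaining is optimal under every increment condition. This is false.

\begin{theo}\label{t3}
For each integer $J\gs1$ there is a process $X$ on a finite set $T$ such that $\Gamma(X)\gs J/2$, although $\E\sup_{s,t}|Y(s)-Y(t)|\ls5$ for each process $Y$ with $Y(s)-Y(t)\prec X(s)-X(t)$, $s,t\in T$.
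\end{theo}

\begin{rema}
We do not decide whether $\Gamma(\ccC)$ and $S(\ccC)$ are comparable for Orlicz functions which fall under neither (A) nor (B). For them we prove only the first assertion of Theorem \ref{t2}.
\end{rema}
Several of our tools come from the theory of buy-at-bulk network design, where K. Talwar \cite{Talw} proved a related comparison between trees and fractional solutions. Lemma \ref{last} is the light tree construction of \cite{KRY}. The use of random samples follows \cite{GKPR}, and the joining of consecutive layers by light trees follows A. Goel and I. Post \cite{GP}. Lemma \ref{round} is a filtering argument in the spirit of \cite{LV}, the sets in Lemma \ref{moat} are the moats of \cite{GW}, and Theorem \ref{t3} uses a set cover obstruction, as do the lower bounds in \cite{CGNS}. Chaining on labelled spanning trees was studied by convex duality in \cite{BDOS}. The scales of Section \ref{s4} are analogous to the sequences $(r_k)$ of \cite{Tal,Bed2}, and shift estimates like Lemma \ref{shift} appear in the work of N. Kalton \cite{Kal}.

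\section{Preliminary results}

We use three standard facts on rearrangements (see \cite{BS}, Chapters 2 and 3). First, $(f+g)^{**}\ls f^{**}+g^{**}$, with equality for nonnegative nonincreasing functions. Second, $f\prec g$ implies $\int f^*h\ls\int g^*h$ for nonincreasing $h\gs0$. Third, $\|f^{**}\|_p\ls\frac p{p-1}\|f\|_p$. Moreover, since $f^*\ls f^{**}(u)$ on $(u,1]$,
\begin{equation}\label{over}
\E(|f|-a)_+\ls ua,\quad\mbox{if}\;\;a\gs f^{**}(u).
\end{equation}
In the rest of this section $\rho$ is a fixed pseudometric and $L=L_\rho$.

\begin{lema}\label{mst}
If $A\subset B$, then $L(A)\ls2L(B)$. Moreover
$$
\frac12q_n\ls m_n\ls\frac1n\sum_{2^j\ls n}2^jq_{2^j},\qquad m_n\ls\frac2n\sum_{2^j\ls n}2^je_j(\rho).
$$
\end{lema}
\begin{dwd}
Walk around a minimal tree of $B$ and skip the points outside $A$. This gives the first claim. In a minimal tree on $\omega_0,\ldots,\omega_n$ each vertex meets an edge at least as long as the distance to its nearest neighbour, so $(n+1)q_n\ls2nm_n$. Joining each $\omega_i$ to the nearest earlier point we get $nm_n\ls q_1+\ldots+q_n$, and $q_i$ is nonincreasing. Finally, among $i+1>2^j$ points some two are within distance $2e_j(\rho)$. We join them, remove one, and repeat for $i=n,\ldots,1$.
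\end{dwd}

\begin{lema}\label{last}
Let $A,B$ be finite sets with a common point $o$. There is a graph on $A\cup B$ of total length at most $3L(A)$ in which each $x\in A$ is joined to $B$ by a path of length at most $2\rho(x,B)$.
\end{lema}
\begin{dwd}
Let $o=x_0,x_1,\ldots,x_r$ be the walk around a minimal tree of $A$, and let $l(j,i)$ be its length between the times $j$ and $i$. Put $h_i:=\rho(x_i,B)$. We mark the index $0$. For $i=1,\ldots,r$ in turn we mark $i$ if
$$
2h_i<h_j+l(j,i),
$$
where $j$ is the last marked index. The graph consists of the tree and of an edge from each marked $x_i$ to a nearest point of $B$. From an unmarked $x_i$ we go back to $x_j$ and then to $B$, which takes at most $2h_i$. Let $H$ be the sum of $h_i$ over marked $i$. Since $h_0=0$, adding the displayed inequalities gives $2H\ls H+2L(A)$.
\end{dwd}
The next lemma replaces a random set by a deterministic one, simultaneously for all $t$.

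\begin{lema}\label{round}
Let $F$ be finite and let $N\subset F$ be a random set which contains a fixed point $o$. There is a set $A$, $o\in A\subset F$, such that
$$
\rho(t,A)\ls4\,\E\rho(t,N)\;\;\mbox{for}\;t\in F,\qquad L(A)\ls4\,\E L(N).
$$
\end{lema}
\begin{dwd}
Put $r(t):=\E\rho(t,N)$, so that $r(o)=0$. Start with $A=\{o\}$, inspect the other points in the order of increasing $r$, and add $t$ if its distance from the current set exceeds $4r(t)$. The first inequality is clear. Distinct $x,y\in A$ satisfy $\rho(x,y)\gs4\max(r(x),r(y))$. Rooting a minimal tree of $A$ at $o$ we see that $L(A)\gs4\sum_{x\in A}r(x)$. By Lemma \ref{mst},
$$
L(A)\ls2L(A\cup N)\ls2L(N)+2\sum_{x\in A}\rho(x,N).
$$
Taking expectations we obtain $L(A)\ls2\E L(N)+\frac12L(A)$.
\end{dwd}

\section{Construction of the extremal process}

\begin{lema}\label{moat}
Let $\rho$ be a pseudometric on $T$ and $x_0,\ldots,x_n\in T$. There are functions $f_1,\ldots,f_n$ on $T$ such that $f_i(x_0)=0$,
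$$
\sum_{i=1}^nf_i(x_i)=\frac12L_\rho(\{x_0,\ldots,x_n\}),\qquad\sum_{i=1}^n|f_i(s)-f_i(t)|\ls\rho(s,t).
$$
\end{lema}
\begin{dwd}
For $r>0$ join $i,j\in\{0,\ldots,n\}$ if $\rho(x_i,x_j)<2r$, and let $\kappa(r)$ be the number of components of this graph. If $i$ is the least index in its component, let $U_i(r)$ be the union of the open balls of radius $r$ around the points $x_j$ of the component. Otherwise let $U_i(r):=\emptyset$. For fixed $r$ these sets are disjoint. Define
$$
f_i(t):=\int_0^\infty1_{U_i(r)}(t)\,dr,\quad1\ls i\ls n.
$$
Since $x_0\in U_0(r)$, we have $f_i(x_0)=0$. A minimal spanning tree has exactly $\kappa(r)-1$ edges of length at least $2r$, hence
$$
\sum_{i=1}^nf_i(x_i)=\int_0^\infty(\kappa(r)-1)dr=\frac12L_\rho(\{x_0,\ldots,x_n\}).
$$
Let $h(t):=\min_j\rho(t,x_j)$. Suppose $h(s)\ls h(t)$ and put $r_1:=\frac12(h(s)+h(t)+\rho(s,t))$, so that $r_1\gs h(t)$. The sum $\sum_i|1_{U_i(r)}(s)-1_{U_i(r)}(t)|$ vanishes for $r\ls h(s)$, is at most $1$ for $r\ls h(t)$, and is always at most $2$. It also vanishes for $r>r_1$, because then the points $x_j$ nearest to $s$ and to $t$ lie in one component. Its integral is therefore at most
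$$
h(t)-h(s)+2(r_1-h(t))=\rho(s,t).
$$
\end{dwd}

\begin{prop}\label{p1}
For pseudometrics $\rho_1,\ldots,\rho_N$ and a finitely supported $\mu$ there is a process $Y$ on $T$, with finitely many paths, such that
$$
Y(s)-Y(t)\prec\sum_{n\ls N}\rho_n(s,t)1_{(0,1/n]},\qquad
\E\sup_{s,t}|Y(s)-Y(t)|\gs\frac12\sum_{n\ls N}m_n(\rho_n,\mu).
$$
\end{prop}
\begin{dwd}
Let $\omega_0,\omega,\omega_{n,i}$ have the law $\mu$ and let $I_n$ be uniform on $\{1,\ldots,n\}$, all independent. For a given $n$ put $x_0:=\omega_0$, $x_{I_n}:=\omega$, and $x_i:=\omega_{n,i}$ for the remaining $i\ls n$. The vector $(x_0,\ldots,x_n)$ has the law $\mu^{\otimes(n+1)}$ and is independent of $I_n$. Apply Lemma \ref{moat} to this vector and $\rho_n$, and set $Z_n:=f_{I_n}$. Averaging over $I_n$ first, we get
$$
\E(Z_n(\omega)-Z_n(\omega_0))=\frac12m_n(\rho_n,\mu),\qquad\E|Z_n(s)-Z_n(t)|\ls\frac1n\rho_n(s,t).
$$
Also $|Z_n(s)-Z_n(t)|\ls\rho_n(s,t)$. The last two bounds mean that $Z_n(s)-Z_n(t)\prec\rho_n(s,t)1_{(0,1/n]}$. Let $Y:=\sum_nZ_n$. The first claim follows from the subadditivity of $f\mapsto f^{**}$. The second follows from evaluating $Y(\omega)-Y(\omega_0)$, as the points $\omega,\omega_0$ are the same for all $n$.
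\end{dwd}
Proposition \ref{p1} and (\ref{chain}) prove that $\frac12\tau(\ccC)\ls S(\ccC)\ls\Gamma(\ccC)$.

\section{Construction of the chain}\label{s4}

A \emph{scale of ratio} $R\gs8$ is a pair of positive sequences $(\lambda_k)_{k\gs0}$, $(u_k)_{k\gs0}$ such that $u_0=1$,
\begin{equation}\label{scale}
\lambda_{k+1}\gs R\lambda_k,\qquad Ru_{k+1}\lambda_{k+1}\ls u_k\lambda_k,
\end{equation}
and for each $k$ at least one of these two inequalities is an equality. The integers $n_k:=\lceil1/u_k\rceil$ increase strictly, $n_0=1$ and $1\ls u_kn_k\ls2$. With $\theta:=R/4$ we define
$$
Q_kf:=\lambda_k\sum_{j\gs0}\theta^{-|j-k|}\frac{f^{**}(u_j)}{\lambda_j},\qquad Qf:=\sum_{k\gs0}Q_kf\cdot1_{(0,u_k]}.
$$
Consecutive numbers $Q_kf/\lambda_k$ differ by a factor of at most $\theta$. Hence
\begin{equation}\label{geom}
Q_kf\gs f^{**}(u_k),\qquad Q_{k+1}f\gs4Q_kf,\qquad4u_{k+1}Q_{k+1}f\ls u_kQ_kf .
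\end{equation}

\begin{prop}\label{p2}
Let $X$ be a process for which all $\ell_k(s,t):=Q_k(X(s)-X(t))$ are finite. Then the $\ell_k$ are pseudometrics and
$$
\Gamma(X)\ls336R^2\,\ccT,\quad\mbox{where}\quad\ccT:=\sup_\mu\sum_{k\gs0}m_{n_k}(\ell_k,\mu).
$$
\end{prop}
\begin{dwd}
The triangle inequality follows from the subadditivity of $f\mapsto f^{**}$. Fix a finite $F\subset T$, a point $o\in F$ and an integer $h\gs1$.
\smallskip

\noindent{\bf Step 1.} We find sets $A_0,\ldots,A_{h-1}\subset F$ containing $o$ such that
\begin{equation}\label{nets}
\max_{t\in F}\sum_{k<h}\ell_k(t,A_k)+\sum_{k<h}u_kL_{\ell_k}(A_k)\ls28\ccT .
\end{equation}
Let $\Delta$ be the $\ell_0$-diameter of $F$. The uniform measure on two points shows that $\Delta\ls2\ccT$. For a sequence $N=(N_k)_{k<h}$ of subsets of $F$ containing $o$ put
$$
\Phi(t,N):=\sum_{k<h}\big(\ell_k(t,N_k)+u_kL_{\ell_k}(N_k)\big).
$$
Given $\mu$ on $F$, take $N_k=\{o,\omega_0,\ldots,\omega_{n_k}\}$. By Lemma \ref{mst}, and since $u_k\ell_k\ls4^{-k}\ell_0$,
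$$
\E\int\ell_k(t,N_k)\mu(dt)\ls2m_{n_k}(\ell_k,\mu),\qquad
u_k\E L_{\ell_k}(N_k)\ls2m_{n_k}(\ell_k,\mu)+4^{-k}\Delta .
$$
So for each $\mu$ there is $N$ with $\int\Phi(t,N)\mu(dt)\ls4\ccT+\frac43\Delta\ls7\ccT$. The minimax theorem for finite games provides a random $N$ such that $\E\Phi(t,N)\ls7\ccT$ for every $t\in F$. Applying Lemma \ref{round} to each $N_k$ and $\ell_k$ we get (\ref{nets}).
\smallskip

\noindent{\bf Step 2.} Put $\delta_k:=\ell_k/\lambda_k$, so that $\delta_k/\theta\ls\delta_{k+1}\ls\theta\delta_k$. We claim that for each pair $e$
\begin{equation}\label{cable}
\E(|X(e)|-R^2\ell_k(e))_+\ls Ru_{k+1}\lambda_{k+1}\delta_k(e).
\end{equation}
Indeed, (\ref{over}) and (\ref{geom}) give $\E(|X(e)|-\ell_j(e))_+\ls u_j\lambda_j\delta_j(e)$ for all $j$. If the second inequality in (\ref{scale}) is an equality, we take $j=k$. Otherwise $\lambda_{k+1}=R\lambda_k$, so $\ell_{k+1}\ls R^2\ell_k$, and we take $j=k+1$.
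\smallskip

\noindent{\bf Step 3.} Set $A_h:=F$. For $k<h$ let $G_k$ be the graph given by Lemma \ref{last} for $A=A_{k+1}$, $B=A_k$ and $\rho=\delta_k$. Its edges receive the thresholds $R^2\ell_k(e)$. By (\ref{cable}), their contribution to $\sum_e\E(|X(e)|-a_e)_+$ is at most
$$
3Ru_{k+1}\lambda_{k+1}L_{\delta_k}(A_{k+1})\ls R^2u_{k+1}L_{\ell_{k+1}}(A_{k+1}).
$$
We add an $\ell_0$-minimal tree of $A_0$ with thresholds $0$. It contributes at most $L_{\ell_0}(A_0)$, as $\E|X(e)|\ls\ell_0(e)$. For the union $G$ of all these graphs, with multiple edges allowed, we obtain
\begin{equation}\label{cost}
\sum_{e\in G}\E(|X(e)|-a_e)_+\ls R^2\sum_{k<h}u_kL_{\ell_k}(A_k)+R^24^{-h}L_{\ell_0}(F).
\end{equation}
Fix $t\in F$ and put $t_h:=t$. For $k=h-1,\ldots,0$ follow the path in $G_k$ from $t_{k+1}$ to a point $t_k\in A_k$, and let $p_k$ be its $\ell_k$-length. Since $\ell_k\ls4^{k-j}\ell_j$ for $j>k$,
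$$
p_k\ls2\ell_k(t_{k+1},A_k)\ls2\ell_k(t,A_k)+2\sum_{k<j<h}4^{k-j}p_j .
$$
Summation gives $\sum p_k\ls2\sum\ell_k(t,A_k)+\frac23\sum p_k$. Thus $t$ is joined to $o$ in $G$ by a path whose thresholds add up to at most $6R^2\sum_{k<h}\ell_k(t,A_k)$.
\smallskip

\noindent
Take a tree of shortest paths from $o$ in $G$, with the thresholds as lengths. It is a chain on $F$, and by (\ref{nets}) and (\ref{cost})
$$
\Gamma(X,F)\ls12R^2\cdot28\ccT+R^24^{-h}L_{\ell_0}(F).
$$
It remains to let $h\ra\infty$.
\end{dwd}

\section{Proof of Theorem \ref{t2}}

To prove (\ref{main}) it is enough to find a scale and a number $B$ such that
\begin{equation}\label{bound}
\|Qf\|_{s,t}\ls B\|f\|_{s,t},\quad\mbox{for all}\;f\;\mbox{and}\;s\neq t .
\end{equation}
Indeed, if $X$ satisfies $\ccC$, then the $\ell_k$ are finite. As $1/n_k\ls u_k$, the sequence with $\rho_{n_k}:=\ell_k/B$ and all other terms zero is admissible. Proposition \ref{p2} then gives $\Gamma(X)\ls336R^2B\tau(\ccC)$.
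\smallskip

\noindent{\bf Case (A).} Let $R=8$ and $\lambda_0:=\varphi^{-1}(1)$. Let $\lambda_{k+1}$ be the least $x\gs8\lambda_k$ with $\varphi(x)/x\gs8\varphi(\lambda_k)/\lambda_k$, and put $u_k:=1/\varphi(\lambda_k)$. This is a scale.
\smallskip

\noindent
We replace $\varphi$ by $x/\lambda_0$ on $[0,\lambda_0]$. The new function is convex and lies between $\varphi$ and $\varphi+1$, so the norm changes by a factor of at most $2$. Let $\alpha(z)$ be the right derivative of $\log\varphi^{-1}(e^z)$. Then $\alpha(\log\varphi(x))=\varphi(x)/(x\varphi'(x))\in(0,1]$ and $\alpha=1$ on $(-\infty,0)$. Hence the total variation $W$ of $\alpha$ is at most $V(\varphi)+1$. For a nonnegative sequence $b=(b_k)_{k\gs0}$ define
$$
|b|:=\inf\Big\{c>0:\;\sum_{k\gs0}\varphi_k(b_k/c)\ls1\Big\},\qquad\varphi_k(x):=u_k\varphi(\lambda_kx).
$$
We put $b_k:=0$ for $k<0$.

\begin{lema}\label{shift}
For each $l\in\mathbb Z$ we have $|(b_{k+l})_{k\gs0}|\ls e(1+|l|W)|b|$.
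\end{lema}
\begin{dwd}
Let $|b|\ls1$ and $z_k:=\log(1/u_k)$. For $z\gs0$,
$$
\log\varphi_k^{-1}(e^{-z})=-\int_0^z\alpha(z_k-x)dx .
$$
Consider the indices with $k\gs0$, $k+l\gs0$, and put
$$
H_k(z):=\int_0^z|\alpha(z_k-x)-\alpha(z_{k+l}-x)|dx,\qquad\zeta_k:=\sup\{z:H_k(z)\ls1\}.
$$
The sequence $z_k$ increases, so $\sum_kH_k(z)\ls|l|Wz$. Therefore at most $|l|Wz$ indices satisfy $\zeta_k<z$, and
$$
\sum_ke^{-\zeta_k}\ls\int_0^\infty|l|Wze^{-z}dz=|l|W .
$$
For $e^{-\zeta_k}\ls y\ls1$ we have $\varphi_{k+l}^{-1}(y)\ls e\varphi_k^{-1}(y)$. The choice $y=\max(\varphi_{k+l}(b_{k+l}),e^{-\zeta_k})$ gives
$$
\varphi_k(b_{k+l}/e)\ls\varphi_{k+l}(b_{k+l})+e^{-\zeta_k}.
$$
The sum over $k$ is at most $1+|l|W$, and the lemma follows by convexity.
\end{dwd}
Let $\|f\|_\varphi\ls1$ and $b_k:=(u_k\lambda_k)^{-1}\int_{u_{k+1}}^{u_k}f^*$. The Jensen inequality on $(0,u_k]$, applied to $f^*1_{(u_{k+1},u_k]}$, gives $\varphi_k(b_k)\ls\int_{u_{k+1}}^{u_k}\varphi(f^*)$. Thus $|b|\ls1$. By (\ref{scale}), $f^{**}(u_j)/\lambda_j\ls\sum_{r\gs j}8^{j-r}b_r$. On $(u_{k+1},u_k]$ the function $Qf$ equals $\sum_{i\ls k}Q_if=:\lambda_kc_k$, and since $\theta=2$,
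$$
c_k\ls\sum_{i\ls k}8^{i-k}\sum_{j\gs0}2^{-|j-i|}\sum_{r\gs j}8^{j-r}b_r\ls\Big(\frac43\Big)^2\sum_{l\in\mathbb Z}2^{-|l|}b_{k+l}.
$$
Lemma \ref{shift} yields $\|Qf\|_\varphi\ls|(c_k)|\ls2e(3+4W)$. So (\ref{bound}) holds with $B=C(1+V(\varphi))$.
\smallskip

\noindent{\bf Case (B).} Take $R:=8^{1/(2\va)}$, $\lambda_k:=R^k$ and $u_k:=R^{-2k}$. For $u_{k+1}<u\ls u_k$, (\ref{geom}) gives
$$
Qf(u)\ls\frac43Q_kf=\frac43\sum_{l=0}^k4^lf^{**}(u_{k-l})+\frac43\sum_{l\gs1}4^lR^{-2l}f^{**}(u_{k+l}).
$$
Since $f^{**}$ and $f^*$ are nonincreasing,
$$
Qf\ls\frac43\sum_{l\gs0}4^l\big(D_{R^{-2l}}+R^{-2l}D_{R^{2l}}\big)f^{**},\qquad f^{**}\ls\sum_{i\gs1}2^{-i}D_{2^i}f^* .
$$
Each of the two operators in the bracket has norm at most $MR^{-2l\va}=M8^{-l}$. Moreover $\|f^{**}\|_{s,t}\ls M\sum_{i\gs1}2^{-i\va}\|f\|_{s,t}\ls2M\va^{-1}\|f\|_{s,t}$. We get (\ref{bound}) with $B=11M^2/\va$.
\smallskip

\noindent{\bf Case (C).} Here $\|f\|_{s,t}=\sup_uf^{**}(u)/(d(s,t)\xi^{**}(u))$. The functions $\xi^{**}(u)$ and $u\xi^{**}(u)$ are continuous and monotone, with limits $\infty$ and $0$ as $u\ra0$. Let $R=8$, $\lambda_k:=\xi^{**}(u_k)$, and let $u_{k+1}$ be the largest number for which (\ref{scale}) holds. This is a scale. For $u_{k+1}<u\ls u_k$,
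$$
\sum_j\lambda_j\min(u,u_j)\ls\frac87(u\lambda_k+u_{k+1}\lambda_{k+1})\ls3u\xi^{**}(u),
$$
that is
\begin{equation}\label{gxi}
\sum_k\lambda_k1_{(0,u_k]}\prec3\xi .
\end{equation}
If $f\prec\xi$, then $Q_kf\ls3\lambda_k$, so (\ref{bound}) holds with $B=9$. Theorems \ref{t2} and \ref{t1} are proved.
\par\rightline{$\blacksquare$}

\section{Proofs of the corollaries}

\begin{dwd}[Proof of Corollary \ref{c1}.]
Let $\rho_n$ be $d$ multiplied by the Lebesgue measure of $\{a>0:n(a)=n\}$. This sequence is admissible, because $\xi^*=\int_0^\infty1_{(0,\P(\xi>a)]}da$ a.e. Hence $\int_0^\infty m_{n(a)}(d,\mu)da\ls\tau(\ccC)\ls2S(\ccC)$.
\smallskip

\noindent
For the converse fix $\mu$ and put
$$
h(u):=\min_A\Big(\int d(t,A)\mu(dt)+uL_d(A)\Big),
$$
where $A$ runs over nonempty subsets of the support of $\mu$. The function $h$ is concave, nondecreasing and piecewise linear, with $h(0)=0$. Let $0<u\ls1$ and $n=\lceil1/u\rceil$. The choice $A=\{\omega_0,\ldots,\omega_n\}$ gives $h(u)\ls4m_n(d,\mu)$. For every $A$ we have $L_d(\{\omega_0,\ldots,\omega_n\})\ls2L_d(A)+2\sum_id(\omega_i,A)$, which gives $m_n(d,\mu)\ls4h(u)$. By (\ref{gxi}),
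$$
\sum_k\lambda_kh(u_k)\ls3\int_0^1\xi^*h'=3\int_0^\infty h(\P(\xi>a))da .
$$
Thus $\sum_k\lambda_km_{n_k}(d,\mu)\ls48\int_0^\infty m_{n(a)}(d,\mu)da$. Since $\ell_k\ls3\lambda_kd$, Proposition \ref{p2} gives the upper bound.
\end{dwd}

\begin{dwd}[Proof of Corollary \ref{c2}.]
Let $\sum d_k^p\ls d^p$. On $(2^{-k-1},2^{-k}]$ the function $\sum_j2^{j/p}d_j1_{(0,2^{-j}]}$ equals $2^{k/p}\sum_{j\ls k}2^{(j-k)/p}d_j$, so its $L_p$ norm is at most $(1-2^{-1/p})^{-1}d$. Thus $\rho_{2^k}:=(1-2^{-1/p})2^{k/p}d_k$ defines an admissible sequence, and the lower bound follows from $q_n\ls2m_n$.
\smallskip

\noindent
Conversely, let $(\rho_n)$ be admissible and put $\sigma_k:=\sum_n\min(1,2^k/n)\rho_n$. Then $\sigma_k(s,t)=g^{**}(2^{-k})$, where $g=\sum_n\rho_n(s,t)1_{(0,1/n]}$. Therefore
\begin{equation}\label{hardy}
\sum_k2^{-k}\sigma_k(s,t)^p\ls2\|g^{**}\|_p^p\ls2\Big(\frac p{p-1}\Big)^pd(s,t)^p .
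\end{equation}
By Lemma \ref{mst} and the superadditivity of $\rho\mapsto q_n(\rho,\mu)$,
$$
\sum_nm_n(\rho_n,\mu)\ls\sum_k\sum_{n\gs2^k}\frac{2^k}nq_{2^k}(\rho_n,\mu)\ls\sum_kq_{2^k}(\sigma_k,\mu).
$$
We take for $d_k$ a fixed multiple of $2^{-k/p}\sigma_k$ and apply Theorem \ref{t2}.
\end{dwd}

\begin{dwd}[Proof of Corollary \ref{c3}.]
Let $\nu$ be the invariant probability measure. The pseudometrics $d_k\ls d$ are continuous, so by weak approximation we may use $\mu=\nu$ in Corollary \ref{c2}. If $d_k$ is invariant and $2\va<e_k(d_k)$, then there are more than $2^k$ disjoint closed $d_k$-balls of radius $\va$. Each ball of this radius thus has measure at most $1/(2^k+1)$, and
$$
q_{2^k}(d_k,\nu)\gs\va\Big(1-\frac1{2^k+1}\Big)^{2^k}\gs\frac\va e .
$$
This proves the lower bound.
\smallskip

\noindent
Now let $Y$ be the process of Proposition \ref{p1} for a finite part of an admissible sequence. Its paths are Lipschitz. Put $X(t):=Y(gt)$, where $g$ is an independent isometry with the Haar distribution. The process $X$ satisfies (\ref{incr}) and has the same mean oscillation as $Y$. Its pseudometrics $\ell_k$, taken for the scale of the case (A), are invariant. So are $\sigma_j:=\sum_k\min(1,2^j/n_k)\ell_k$, and the $\sigma_j/B$ satisfy (\ref{hardy}). Let $k(j)$ be the least $k$ with $n_k\gs2^j$. By (\ref{geom}), for $k\gs k(j)$,
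$$
\frac{2^j}{n_k}\ell_k\ls2^j4^{k(j)-k}u_{k(j)}\ell_{k(j)}\ls2\cdot4^{k(j)-k}\sigma_j .
$$
The last inequality of Lemma \ref{mst} now gives $\sum_km_{n_k}(\ell_k,\mu)\ls6\sum_je_j(\sigma_j)$ for every $\mu$. By Propositions \ref{p1} and \ref{p2}, $\tau(\ccC)$ is bounded by the supremum in the statement, up to a factor depending on $p$. By Theorem \ref{t2} the same is true of $S(T,d,x^p)$.
\end{dwd}

\begin{dwd}[Proof of Corollary \ref{c4}.]
Constants here may depend on $\beta$. A ball of radius $\va_j$ has Haar measure of order $2^{-j}\va_j$, so the majorizing integral of the Haar measure is of order $\sum_j(j+1)^{-\beta/2}$. By averaging over translations and convexity, no other measure does better.
\smallskip

\noindent
Given numbers $a_k\in[1/k,1]$, let $j(k)$ be the integer nearest to the solution of $4^j=2^kk^{-\beta}/a_k$. Then $j(k)=k/2+O(\log k)$, and for large $k$ both $\va_{j(k)}$ and $a_k2^{j(k)-k}$ are of order $2^{-k/2}a_k^{1/2}k^{-\beta/2}$.
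\smallskip

\noindent
Let $d_k$ be translation invariant with $\sum d_k^2\ls d^2$, and let $\alpha_k$ be the supremum of $d_k((0,0),(x,0))/|x|$. By subadditivity this supremum is the limit as $x\ra0$, so $\sum\alpha_k^2\ls1$. Put $a_k:=\max(\alpha_k,1/k)$. Covering $T$ by products of $2^{k-j(k)}$ arcs and $2^{j(k)}$ cylinders we get $e_k(d_k)\ls a_k2^{j(k)-k}+\va_{j(k)}$ for large $k$. By the H\"older inequality,
$$
\sum_ka_k^{1/2}k^{-\beta/2}\ls\Big(\sum_ka_k^2\Big)^{1/4}\Big(\sum_kk^{-2\beta/3}\Big)^{3/4}.
$$
For $\beta>3/2$ Corollary \ref{c3} thus gives $S(T,d,x^2)<\infty$.
\smallskip

\noindent
By monotonicity it remains to treat $\beta=3/2$. For large $k$ take $a_k:=k^{-1/2}/\log k$ and
$$
d_k((x,z),(x',z')):=a_k|x-x'|+\va_{j(k)}1_{\{z\wedge z'\ls j(k)\}} .
$$
The sequence $j(k)$ takes each value at most three times, so $\sum d_k^2\ls Cd^2$. There are $2^{k+1}$ points with mutual $d_k$-distances at least $\min(a_k2^{j(k)-k},\va_{j(k)})$. Hence $\sum2^{k/2}e_k(d_k)$ diverges together with $\sum k^{-1}(\log k)^{-1/2}$.
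\end{dwd}

\section{The case of unrestricted conditions}

In this section we prove Theorem \ref{t3}. Put $W_0:=4J(J+1)$, $W_{j+1}:=9^{W_j}W_j$ and $D:=8W_J$. Let $\ccA$ be the family of subsets of $\{1,\ldots,D\}$ with $D/2$ elements. The set $T$ consists of all initial segments, including the empty one $o$, of the words
$$
y_1A_1y_2A_2\ldots y_JA_J,\qquad y_i\in A_i\in\ccA .
$$
A \emph{cell} of order $j$, $0\ls j\ls J$, is a sequence $\gamma=(A_1,\ldots,A_j)$. Its weight is $w(\gamma):=(J+1)^{-1}|\ccA|^{-j}$, so all the weights add up to $1$. Let $T_\gamma$ be the set of words whose first $j$ sets are $A_1,\ldots,A_j$, and let $P_\gamma$ consist of those of length exactly $2j$. The $\gamma$-\emph{label} of $t\in T_\gamma$ is $0$ if $t\in P_\gamma$, and the letter $y_{j+1}$ of $t$ otherwise.
\smallskip

\noindent
To define $X$, choose a cell $\gamma$ with probability $w(\gamma)$ and put $X=0$ outside $T_\gamma$. On $T_\gamma$ there are three possibilities. With probability $1/2$ we assign independent fair bits to the labels $0,\ldots,D$, and $X(t)$ is the bit of the $\gamma$-label of $t$. With probability $1/(2J)$ we put $X=J$. Otherwise $X=0$.
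\smallskip

\begin{dwd}[Proof of the upper bound in Theorem \ref{t3}.]
Words with the same sequence of sets belong to the same sets $T_\gamma$, so the values of $X$ at them differ by at most $1$. If $\gamma$ has order less than $J$, $v\in P_\gamma$ and $y\in A\in\ccA$, then
$$
\E|X(vy)-X(v)|=\frac14w(\gamma),\qquad\E|X(vyA)-X(vy)|\ls w(\gamma A).
$$
These three bounds pass to $Y$. Let $Y_\gamma$ be the average of $Y$ over $P_\gamma$. Let $U_\gamma$ be the average of $|Y(vy)-Y(v)|$ over $v\in P_\gamma$, $1\ls y\ls D$, and let $U'_{\gamma A}$ be the average of $|Y(vyA)-Y(vy)|$ over $v\in P_\gamma$, $y\in A$. Since $A$ contains half of the letters, $|Y_{\gamma A}-Y_\gamma|\ls2U_\gamma+U'_{\gamma A}$. Consequently, a.s.
$$
\max_{t\in T}|Y(t)-Y(o)|\ls1+2\sum_\gamma U_\gamma+\sum_{\gamma,A}U'_{\gamma A}.
$$
The right-hand side has mean at most $5/2$.
\end{dwd}

\begin{dwd}[Proof of the lower bound in Theorem \ref{t3}.]
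Suppose some chain on $T$ gives a value less than $J/2$ in the definition of $\Gamma(X,T)$. In particular all $a_e<J/2$. Call an edge $\gamma$-\emph{costly} if it has exactly one end in $T_\gamma$, or if both ends are in $T_\gamma$, their $\gamma$-labels differ and $a_e<1/2$. For such an edge, the event that $\gamma$ is chosen contributes at least $w(\gamma)/8$ to $\E(|X(e)|-a_e)_+$. Let $c(\gamma)$ be the number of $\gamma$-costly edges. The events are disjoint, so $\sum_\gamma w(\gamma)c(\gamma)\ls4J$. Define
$$
W(\gamma):=\frac1{w(\gamma)}\sum_{\gamma'}w(\gamma')c(\gamma'),
$$
where $\gamma'$ runs over $\gamma$ and all its extensions. The empty cell $\gamma_0$ has $W(\gamma_0)\ls W_0$. For a cell of order less than $J$, $W(\gamma)$ is $c(\gamma)$ plus the average of $W(\gamma A)$ over $A\in\ccA$.
\smallskip

\noindent
Suppose $\gamma_j$ is a cell of order $j<J$ with $W(\gamma_j)\ls W_j$. Let $\Lambda_j$ consist of $0$ and the $\gamma_j$-labels of those ends of $\gamma_j$-costly edges which lie in $T_{\gamma_j}$. It contains $r\ls2W_j\ls D/4$ nonzero labels. The proportion of $A\in\ccA$ disjoint from $\Lambda_j$ is
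$$
\prod_{i=0}^{r-1}\frac{D/2-i}{D-i}\gs3^{-r}\gs9^{-W_j}.
$$
Hence there is $A_{j+1}$ disjoint from $\Lambda_j$ such that $\gamma_{j+1}:=\gamma_jA_{j+1}$ satisfies $W(\gamma_{j+1})\ls W_{j+1}$. In this way we obtain $\gamma_0,\ldots,\gamma_J$.
\smallskip

\noindent
Consider the path in the tree from $o$ to a point of $T_{\gamma_J}$. Let $t_j$ be its first vertex from which on the path stays in $T_{\gamma_j}$. The vertices $t_0=o,t_1,\ldots,t_J$ appear in this order. For $j<J$ the $\gamma_j$-label of $t_j$ lies in $\Lambda_j$, because either $t_j=o$ or $t_j$ is the end of an edge entering $T_{\gamma_j}$. The $\gamma_j$-label of $t_{j+1}$ lies in $A_{j+1}$, so it is outside $\Lambda_j$. Between $t_j$ and $t_{j+1}$ there is therefore an edge inside $T_{\gamma_j}$ which leads from a label in $\Lambda_j$ to a label outside $\Lambda_j$. This edge is not $\gamma_j$-costly, so its threshold is at least $1/2$. The thresholds on the path thus add up to at least $J/2$, which is a contradiction.
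\end{dwd}

\end{document}
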